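\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\sH{\mathscr H}\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cW{\mathcal W}\def\wh{\widehat}\def\wt{\widetilde}
\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CE}{CE}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator*{\colim}{colim}

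\begin{document}
\title{Realization and rigidity of higher torsion in a fixed fiber dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, at each odd prime $p$ and up to an absolute constant, the fiber dimension needed to realize higher torsion. If $X=M\times D^4$ has dimension $d\ge9$, every stable family of $h$-cobordisms on $X$ with at most $(p-1)(d-5)-4$ parameters is realized $p$-adically on $X$ itself. The factor $p-1$ is optimal. We also prove that the Bismut--Lott torsion vanishes for every smooth bundle of odd-dimensional spheres over the classifying space of a compact Lie group which contains a trivial disc bundle.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Bismut and Lott \cite{BL} extended the Ray--Singer analytic torsion to smooth fiber bundles. Topological counterparts were constructed by Igusa and Klein \cite{I2} and by Dwyer, Weiss and Williams \cite{DWW}. Igusa's axioms \cite{I3} made a gluing formula the main step in comparing them. Zhu \cite{Zh} proved that formula for an acyclic cutting hypersurface. Puchol, Zhang and Zhu proved it in general \cite{PZZ1} (see also \cite{Ya}) and deduced the comparison for trivial coefficients \cite{PZZ2}.

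The topological torsion is a stable invariant: it does not change when the fibers are multiplied by a disc. Stably, families of $h$-cobordisms are classified by their torsion in algebraic $K$-theory, and every torsion occurs \cite{WJR}. Analytic torsion, however, is an invariant of a bundle of a given finite dimension. This raises the question of which torsions occur in that dimension.

Igusa's stability theorem \cite{I1} answers the question for families with at most about $d/3$ parameters on a $d$-manifold. Krannich \cite{Kr} reached about $d$ parameters for even-dimensional discs at large primes. Rationally the stable range of a high-dimensional disc is exactly $d-4$, by Krannich and Randal-Williams \cite{KRW}; see \cite{GKK}, \cite{LM} for other manifolds. So no connectivity theorem for the stabilization map can go beyond about $d$ parameters. We show that realization goes much further, and we find where it stops.

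For a compact smooth manifold $X$, let $C(X)$ be the group of diffeomorphisms of $X\times I$ fixing a neighborhood of $X\times0\cup\partial X\times I$. Put
\begin{equation}
H(X)=BC(X),\qquad \sH(X)=\colim_jH(X\times D^j).
\end{equation}
Thus $H(X)$ classifies bundles of $h$-cobordisms on $X$ whose fibers are diffeomorphic to $X\times I$. Fix an odd prime $p$ and denote $p$-completion by a hat. We say that $f:S\to\sH(X)$ is \emph{realized $p$-adically on $X$} if its composite with $\sH(X)\to\wh\sH(X)$ lifts up to homotopy to $\wh H(X)$. If $S$ is a finite complex with $p$-torsion reduced homology, this means that $f$ comes from an actual bundle of $h$-cobordisms on $X$.

Our main theorem is the following.

\begin{thm}\label{tA}
Let $M$ be a compact connected smooth manifold, and suppose that $X=M\times D^4$ has dimension $d\ge9$. Put
\begin{equation}\label{eN}
N=(p-1)(d-5)-4.
\end{equation}
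Every map from a finite complex of dimension at most $N$ to $\sH(X)$ is realized $p$-adically on $X$. In particular $H(X)\to\sH(X)$ is onto on mod $p$ homology in degrees at most $N$.
\end{thm}

There is no hypothesis on $\pi_1M$ or on the tangent bundle. The factor $p-1$ cannot be improved.

\begin{thm}\label{tB}
Let $d\ge6p+7$ and $X=(S^1\times D^{d-1})\natural(S^5\times D^{d-5})$. There is a map from a finite complex of dimension at most $(p-1)(d+2)+4$ to $\sH(X)$ which is not realized $p$-adically on $X$.
\end{thm}

So, within the stated ranges of $d$, families with $n$ parameters can be realized when $d\ge\frac n{p-1}+7$, and in general cannot be realized when $d\le\frac n{p-1}-4$.

We now turn to analytic torsion. Let $n$ be odd. By a \emph{marked $S^n$-bundle} we mean a smooth bundle $E\to S$ with fiber $S^n$ together with a subbundle $S\times D^n\subset E$. For $k\ge1$ let $\mathscr T_k(E)\in H^{4k}(S;\R)$ be its Bismut--Lott torsion class with trivial coefficients. Let $L_{k,n}\subset\R$ be the group generated by the numbers $\int_{S^{4k}}\mathscr T_k(E)$, where $E$ runs over the marked $S^n$-bundles on $S^{4k}$. It lies in an infinite cyclic group $L_k$ of stable values (Section \ref{ssBL}).

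\begin{cor}\label{cC}
{\rm(a)} For $d\ge9$ and $1\le k\le N$, the cokernel of $\pi_kH(D^d)\to\pi_k\sH(D^d)$ is finite of order prime to $p$.

{\rm(b)} For odd $n\ge11$ and all $k\ge1$, the index of $L_{k,n}$ in $L_k$ is finite. It is prime to every odd $p$ with $(p-1)(n-6)\ge4k+4$.
\end{cor}

Over an infinite-dimensional base the behavior is the opposite.

\begin{thm}\label{tD}
Let $G$ be a compact Lie group. For every $d$ and every map $BG\to H(D^d)$, the composite $BG\to\sH(D^d)$ is zero on reduced rational cohomology. In particular $\mathscr T_k(E)=0$ for every marked $S^n$-bundle $E\to BG$ and every $k\ge1$.
\end{thm}

Stable families over $\mathbb CP^\infty$ with nonzero torsion do exist (Remark \ref{rP}). By Theorem \ref{tD}, none of them can be realized in any finite dimension.

The proof of Theorem \ref{tA} has three parts. We first represent a $K$-theory class by a family of $3$-dimensional relative complexes. We then thicken this family to a family of $d$-manifolds glued by self-embeddings. A Galois automorphism of the little discs operad kills the obstructions until its weights reach $p-1$, which explains the range. Finally we replace the self-embeddings by diffeomorphisms of a compact manifold. The obstructions to this have coefficients in unknown unstable groups, but these are polynomial functors of the handles, and a suitable integer matrix kills their nonconstant part. We prove nothing about injectivity of the stabilization map, or about the prime $2$.

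Several of the ideas have earlier sources. Trivial handles are used as in Waldhausen's manifold approach (see \cite{WJR}), and self-embeddings of handlebodies as in \cite{Kr}, \cite{KRW}. The Galois action and its use in embedding calculus are due to Boavida de Brito and Horel \cite{BH1}, \cite{BH2}. Szymik \cite{Sz} used Scorichenko's theorem to compare automorphism groups with general linear groups. The closest result in spirit is the rational destabilization of topological Pontryagin classes by Krannich and Kupers \cite{KK2}.

Section \ref{s1} states the results that we quote and deduces Corollary \ref{cC}. Section \ref{s2} reduces Theorem \ref{tA} to three propositions and proves the third. The other two are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} contains the proofs of Theorems \ref{tB} and \ref{tD}.

\section{Bundles of $h$-cobordisms and their torsion}\label{s1}

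We fix conventions in Section \ref{ss11}, recall the topological results in Section \ref{ss12}, and treat analytic torsion in Section \ref{ssBL}.

\subsection{Conventions}\label{ss11}
Categories are $\infty$-categories. Fibers, limits, colimits and quotients are taken in the homotopical sense. Corners are rounded when necessary. A codimension zero embedding induces a map on $H$, by extending concordances by the identity. Juxtaposition makes $H(X\times D^j)$ a $j$-fold loop space.

We write $\wh Z$ for the Bousfield $H\F_p$-localization of $Z$. It preserves finite products and can be applied fiberwise, and limits of local spaces are local. On connected nilpotent spaces it is the $p$-completion of \cite{BK}. There it preserves fiber sequences, and $\pi_i\wh Z$ is a natural extension of $\mathrm{Hom}(\Z/p^\infty,\pi_{i-1}Z)$ by $\mathrm{Ext}(\Z/p^\infty,\pi_iZ)$.

\subsection{Smooth torsion and concordance embeddings}\label{ss12}
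Let $A(X)$ be Waldhausen's $K$-theory of retractive spaces over $X$, and let $\Wh(X)$ be the smooth Whitehead space. A subscript $0$ denotes the base point component.

\begin{thm}[{\cite{Wa}, \cite[\S\S8, 11, 12]{DWW}, \cite{WJR}}]\label{tW}
{\rm(a)} There is a natural splitting of infinite loop spaces $A(X)\simeq Q(X_+)\times\Wh(X)$.

{\rm(b)} A fibration $E\to S$ with homotopy finite fibers and a map $E\to X$ has a characteristic $\chi:S\to A(X)\to\Wh(X)$, sending $s$ to the class of $E_s\sqcup X$. If $E$ is a bundle of compact smooth manifolds, then $\chi$ has a preferred null-homotopy, natural in $S$ and $X$.

{\rm(c)} Applied to the universal bundle of $h$-cobordisms, which is fiber homotopically trivialized, this gives the smooth torsion $\tau:H(X)\to\Omega\Wh(X)$. It is a natural transformation for codimension zero inclusions and is compatible with stabilization. It induces an equivalence of $H$-spaces $\sH(X)\simeq\Omega_0\Wh(X)$.
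\end{thm}

For a neat submanifold $P\subset X$, let $\CE(P,X)$ be the space of concordance embeddings $P\times I\to X\times I$. We write $X\setminus P$ for the complement of an open tubular neighborhood. The following facts are due to Hudson and Goodwillie \cite{G1}. They are collected in \cite[\S\S1--2]{GKK}.

\begin{thm}\label{tG}
Let $P,P_1,\dots,P_a\subset X^d$ be disjoint, each a union of neat discs of codimension at least $3$.

{\rm(a)} The space $\CE(P,X)$ is connected, and there are fiber sequences
\begin{gather*}
C(X\setminus P)\to C(X)\to\CE(P,X),\\
\Emb_\partial(P\times I,X\times I)\to\CE(P,X)\to\Emb_\partial(P,X).
\end{gather*}

{\rm(b)} The $a$-cube of spaces $\CE(P,X\setminus\bigcup_{j\in T}P_j)$, $T\subset\{1,\dots,a\}$, has connected total fiber.

{\rm(c)} If $P=D^q$, the scanning map $\CE(D^q,X)\to\Omega\CE(D^{q-1},X)$ is $2(d-q-2)$-connected.
\end{thm}

\subsection{Analytic torsion of marked sphere bundles}\label{ssBL}
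For closed oriented odd-dimensional fibers with unipotent monodromy, $\mathscr T_k$ is a nonzero universal multiple of the Igusa--Klein torsion \cite{PZZ2}. We rescale the latter so that they agree, and we use four of its properties \cite{I2}, \cite{I3}:
\begin{itemize}
\item it extends to fibers with boundary and is stable, so it defines a class $\mathbf t_k\in H^{4k}(\sH(*);\R)$;
\item it satisfies inclusion--exclusion under gluing;
\item it vanishes for closed even-dimensional fibers with stably trivial vertical tangent bundle;
\item $\mathbf t_k$ is nonzero on the finitely generated rank one group $\pi_{4k}\sH(*)$.
\end{itemize}
We define $L_k\subset\R$ to be the image of this group under $\mathbf t_k$.

In a marked $S^n$-bundle $E$, the complement of the marked disc is a $D^n$-bundle with trivialized boundary. It gives a map $f_E:S\to H(D^{n-1})$. Conversely, let $W$ be the bundle classified by $f:S\to H(D^{n-1})$. Its vertical tangent bundle is trivial, and its double $DW$ is a marked $S^n$-bundle. By gluing,
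\begin{equation}\label{eBL}
\mathscr T_k(E)=f_E^*\mathbf t_k,\qquad\mathscr T_k(DW)=2f^*\mathbf t_k.
\end{equation}
For $S=BG$ the classes are defined through finite-dimensional approximations.

\begin{proof}[Proof of Corollary \ref{cC}, assuming Theorem \ref{tA}]
For $d\ge9$ the groups $\pi_kH(D^d)$ are finitely generated \cite{Ku}, and so are the stable groups by \cite{I1}. Completion therefore tensors them with $\Z_p$, and (a) is the case $S=S^k$ of Theorem \ref{tA}. Part (b) follows from (a) and \eqref{eBL}.
\end{proof}

\section{The realization theorem}\label{s2}

In Sections \ref{s2}--\ref{s4} we keep the notation of Theorem \ref{tA} and put $\Lambda=\Z[\pi_1M]$. We state three propositions in Section \ref{ss21}, deduce the theorem in Section \ref{ss22}, and prove the third proposition in Section \ref{ss23}.

\subsection{The three parts of the proof}\label{ss21}
Let $\cG_g$ be the monoid of self-equivalences of $K_g=M\vee\bigvee^gS^2$ as a retractive space over $M$. Then $\pi_0\cG_g=\GL_g(\Lambda)$. Put $\cG=\colim_g\cG_g$.

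\begin{prop}\label{p1}
The canonical map $B\cG^+\to A(M)_0$ is an equivalence.
\end{prop}

Put $m=d-3$. A \emph{structure} on an $m$-manifold $Y$ is a map $\ell:Y\to M$ with an isomorphism $TY\cong\ell^*TM\oplus\R$. For $d$-manifolds we use $\ell^*TM\oplus\R^4$. A \emph{structured embedding} is an embedding together with a homotopy between the two structures on its source.

Let $Y_r\subset M\times[0,2]$ be the union of $M\times I$ and $r$ standard trivial $3$-handles lying in a ball. Put
\begin{equation}
U_r=Y_r\times D^3,\qquad\partial_0Y_r=M\times0,\qquad\partial_0U_r=M\times0\times D^3.
\end{equation}
These manifolds are structured, $U_0=X$, and $U_r\simeq M\vee\bigvee^rS^3$ as retractive spaces. Let $\Emb(U_r,U_s)$ be the space of structured embeddings relative to $\partial_0$, with no condition on the rest of the boundary. Consider the forgetful map to maps of retractive spaces,
\begin{equation}\label{eforget}
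\Emb(U_r,U_s)\longrightarrow\Map(U_r,U_s).
\end{equation}
Its fibers are those of the inclusion of embeddings into immersions. The source manifold has only $3$-handles relative to $\partial_0$, so by general position \eqref{eforget} is $(d-7)$-connected, and $d-7\ge2$. Both sides have $\pi_0=\mathrm{Hom}_\Lambda(\Lambda^r,\Lambda^s)$.

Let $\cE_r\subset\Emb(U_r,U_r)$ and $\cA_r\subset\Map(U_r,U_r)$ consist of the simple homotopy equivalences. Let $\wh{B\cE_r}$ be the fiberwise completion of $B\cE_r\to B\cA_r$.

\begin{prop}\label{p2}
There is a pointed map $B'\to\wh{B\cE_r}$ such that $B'\to B\cA_r$ has $(N+1)$-connected fiber.
\end{prop}

By \eqref{eforget}, the formula $F_i(\Lambda^r)=\pi_i\wh H(U_r)$ defines a functor on finitely generated free $\Lambda$-modules. Write $F_i=F_i(0)\oplus\wt F_i$.

\begin{prop}\label{p3}
For every $n>N$ there is $u\in\SL_n(\Z)$ such that $\wt F_i(1\otimes u)-\mathrm{id}$ is an automorphism of $\wt F_i(\Lambda^g\otimes\Z^n)$ for all $g$ and all $i\le N$.
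\end{prop}

\subsection{Proof of Theorem \ref{tA}}\label{ss22}
We may assume that $f:S\to\sH(X)$ is a pointed map of connected spaces. By Theorem \ref{tW}(a), Proposition \ref{p1} and compactness, $\tau f$ lifts to a map $S\to\Omega B\cG_g^+$ for some $g$. Let $Z$ be the fiber of $B\cG_g\to B\cG_g^+$, which is acyclic. The lift amounts to a map $a:S\to Z$ with a null-homotopy of $S\to B\cG_g$. We take $a$ cellular, so it lands in the skeleton $Z^{(N)}$.

Choose $n>N$ prime to $p$, and $u$ as in Proposition \ref{p3}. Write $U,\cE,\cA$ for $U_{gn},\cE_{gn},\cA_{gn}$.

\textbf{Step 1. Compact models.}
Every $e\in\cE$ is isotopic, without regard to $\partial_0$, to a diffeomorphism of $U$. Indeed, push $e$ into the interior. As $U$ has a spine of codimension at least $3$, the complement of the image is an $h$-cobordism. Its torsion is zero, so it is a collar.

Put $V=U\times I$. Let $J\subset\Emb(U,\partial V)$ be the $\Diff(V)$-orbit of the inclusion of $U\times0$, in the space of ordinary embeddings. It is a union of components, and $\cE$ preserves it by the preceding paragraph. Set
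\[
\cM=J/\!/(\Diff(V)\times\cE).
\]
By isotopy extension $J/\!/\Diff(V)\simeq BC(U)$. So there is a fiber sequence
\begin{equation}\label{eM}
H(U)\longrightarrow\cM\longrightarrow B\cE.
\end{equation}
The monodromy of $e$ is conjugation by a diffeomorphism isotopic to $e$, which is the map induced by $e$ on $H(U)$.

Over $\cM$ there is a smooth bundle with fiber $V$. The tautological embedding makes it fiber homotopy equivalent to the pull-back of the universal fibration over $B\cA$. Let $\cW$ be the fiber of $\chi:B\cA\to\Wh(M)$. Theorem \ref{tW}(b) gives a map $\cM\to\cW$ over $B\cA$. Its restriction to $H(U)$ is the composite
\begin{equation}\label{etau}
H(U)\xrightarrow{\ \iota\ }H(X)\xrightarrow{\ \tau\ }\Omega\Wh(M),
\end{equation}
where $\iota$ is induced by $U\subset M\times[0,2]\times D^3\cong X$.

The fiber of $\cM\to B\cA$ is nilpotent, since it fibers over a $2$-connected space with the simple fiber $H(U)$. Completing fiberwise over $B\cA$, we obtain a fibration $\wh\cM\to\wh{B\cE}$ with fiber $\wh H(U)$, and a map $\wh\cM\to\wh\cW$.

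\textbf{Step 2. A family of complexes.}
Lift $u$ to a pointed self-equivalence of $\bigvee^nS^1$. The fiberwise smash product $K_g\wedge\bigvee^nS^1\simeq U$ gives a map $B\cG_g\times S^1\to B\Aut(U)$. Since $\pi_1Z$ is perfect and $\det u=1$, it restricts to
\[
w:Z\times S^1\longrightarrow B\cA.
\]
By Waldhausen's additivity theorem \cite{Wa}, the characteristic of the family over $B\cG_g$ is a constant plus $-n$ times the canonical map $B\cG_g\to\Wh(M)$.

\textbf{Step 3. A section.}
By Proposition \ref{p2}, $w$ has a pointed lift to $B'$ on the $(N+2)$-skeleton. We lift it further to $\wh\cM$. A pointed lift exists on $*\times S^1$, because $\wh H(U)$ is connected. The obstructions to extending it over the $(N+1)$-skeleton lie in
\[
H^{i+1}\big(Z\times S^1,\ *\times S^1;\ F_i(0)\oplus\wt F_i(\Lambda^g\otimes\Z^n)\big),\qquad i\le N.
\]
The first coefficient system is constant, and its cohomology vanishes because $Z$ is acyclic. The second has no cohomology on $S^1$ by Proposition \ref{p3}, hence none on $Z\times S^1$. We obtain a pointed lift $\sigma:Z^{(N+1)}\to\wh\cM$.

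The given null-homotopy of $S\to B\cG_g$ induces one of $wa$. It lifts to a null-homotopy in $B'$, since $\dim S\le N$. Lifting this homotopy to $\wh\cM$ deforms $\sigma a$ to a map $f':S\to\wh H(U)$.

\textbf{Step 4. Its torsion.}
The characteristic extends over $B\cG_g^+$. This trivializes the principal fibration $\cW$ over $Z$. In this trivialization $\sigma$ gives a pointed map from $Z^{(N+1)}$ to the infinite loop space $\wh\sH(X)$. As $Z$ is acyclic, $\Sigma^\infty Z^{(N+1)}$ is a wedge of $(N+1)$-spheres. So this map is null on $Z^{(N)}$, and therefore on $S$.

Over $S$ the null-homotopy of $wa$ gives a second trivialization. By \eqref{etau}, the same section is $\tau\iota f'$ in the second trivialization. The two trivializations differ by translation by the composite
\[
S\longrightarrow\Omega B\cG_g^+\xrightarrow{\ \Omega\chi\ }\Omega\Wh(M),
\]
which is $-n\tau f$ by Step 2. Hence $\tau\iota f'\simeq\pm n\tau f$ after completion. Multiplication by $n$ is an equivalence of the $4$-fold loop space $\wh H(X)$, and $\tau$ is an $H$-map. Dividing $\iota f'$ by $\pm n$ gives the required lift of $f$. \qed

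\subsection{Proof of Proposition \ref{p3}}\label{ss23}

\begin{lemma}\label{lpoly}
The functor $F_i$ is polynomial of degree at most $i$, in the sense of Eilenberg and Mac Lane.
\end{lemma}

\begin{proof}
By Section \ref{ss11}, it suffices to show that $\Lambda^r\mapsto\pi_iC(U_r)$ has degree at most $i$. Let $P_1,\dots,P_r\subset U_r$ be the cocores of the handles. They have codimension $3$. For $T\subset\{1,\dots,r\}$ put $U_T=U_r\setminus\bigcup_{j\notin T}P_j$. The cross-effect decomposition is
\[
\pi_iC(U_T)=\bigoplus_{T'\subset T}c_i(T').
\]
We must show that $c_i(T')=0$ for $|T'|>i$. For $i=0$ this follows from Theorem \ref{tG}(a). For $i\ge1$ and $r\in T$, the same theorem identifies $\pi_i\CE(P_r,U_T)$ with the sum of the terms with $r\in T'$.

Consider the $i$-cube of the spaces $\CE(P_r,U_T)$ with $T\supset\{i+1,\dots,r\}$, where $r>i$. On homotopy groups of positive degree its maps are inclusions of these summands. Take fibers in one direction after another. Each step replaces a group by a cokernel and lowers its degree by one. After $i$ steps, the sum of the $c_i(T')$ with $T'\supset\{1,\dots,i,r\}$ injects into $\pi_0$ of the total fiber. That set is a point by Theorem \ref{tG}(b).
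\end{proof}

Choose $u\in\SL_n(\Z)$ whose reduction mod $p$ is multiplication by a generator $\lambda$ of the norm one subgroup of $\F_{p^n}^\times$. Its eigenvalues mod $p$ are the $\lambda^{p^j}$, and $\lambda$ has order $1+p+\dots+p^{n-1}$.

A product of $s$ eigenvalues, with $1\le s<n$, is never $1$. Indeed, after cyclic carrying modulo $p^n-1$, a sum of $s$ powers of $p$ has between $1$ and $s$ nonzero digits in base $p$. A multiple of $1+p+\dots+p^{n-1}$ between $1$ and $p^n-1$ has $n$ nonzero digits.

Let $\mathfrak I$ be the augmentation ideal of the group ring of the additive group $M_n(\Z)$. Matrix multiplication makes $R=(\mathfrak I/\mathfrak I^{N+1})\otimes\Z_{(p)}$ a finite $\Z_{(p)}$-algebra, with unit $[1]-[0]$. By Lemma \ref{lpoly}, $\wt F_i(\Lambda^g\otimes\Z^n)$ is an $R$-module for $i\le N$. Left multiplication by $[u]$ on
\[
\mathfrak I^s/\mathfrak I^{s+1}=\mathrm{Sym}^sM_n(\Z),\qquad1\le s\le N,
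\]
has no eigenvalue $1$ mod $p$. Hence $[u]-[1]$ is a unit of $R$, which proves Proposition \ref{p3}. \qed

\section{Representing $K$-theory by wedges of $2$-spheres}\label{s3}

This section proves Proposition \ref{p1}. Put $\cG^{\rm st}=\colim_g\Aut(\Sigma^\infty K_g)$, where suspension is fiberwise over $M$. Then $A(M)_0=(B\cG^{\rm st})^+$ by \cite{Wa}. Both plus constructions are infinite loop spaces by the group completion theorem. So it suffices to show that $B\cG\to B\cG^{\rm st}$ is an integral homology equivalence. We introduce a class of coefficients in Section \ref{ss31} and make the comparison in Section \ref{ss32}.

\subsection{Tensor modules}\label{ss31}

\begin{defn}
Let $F$ be a functor from finitely generated free $\Lambda$-modules to abelian groups, with $a\ge0$ contravariant and $a+w$ covariant variables, additive in each. We call the $\GL(\Lambda)$-module $\colim_gF(\Lambda^g,\dots,\Lambda^g)$ a \emph{tensor module of weight $w$}.
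\end{defn}

\begin{lemma}\label{lSc}
If $T$ is a tensor module of positive weight, then $H_*(\GL(\Lambda);T)=0$.
\end{lemma}

\begin{proof}
By Scorichenko's theorem (see \cite[\S5]{Dj}), the stable homology of the general linear groups of any ring with coefficients in a polynomial bifunctor vanishes if the Hochschild homology of the bifunctor vanishes. Resolve $F$ by sums of the functors $x_1^*\otimes\dots\otimes x_a^*\otimes y_1\otimes\dots\otimes y_{a+w}$, with tensor products over $\Z$. For these, the Hochschild homology is $\mathrm{Tor}$ between a functor of degree $a$ and a tensor product of $a+w$ functors which vanish at $0$. It is zero for $w>0$ by Pirashvili's vanishing lemma (see \cite{FFPS}).
\end{proof}

\begin{defn}
For $w,c\ge0$, the chain complexes with $\cG$-action \emph{of type $(w,c)$} form the smallest class which contains the tensor modules of weight at least $w$, placed in degree $c$, and is closed under colimits, extensions, and limits of towers whose maps have connectivity tending to infinity. A spectrum or pointed space with $\cG$-action has type $(w,c)$ if its reduced chain complex has.
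\end{defn}

A tensor product of objects of types $(w,c)$ and $(w',c')$ has type $(w+w',c+c')$. This holds because tensor products and $\mathrm{Tor}$ groups of tensor modules are tensor modules. If a spectrum $E$ has type $(w,c)$ with $c\ge1$, two consequences follow.
\begin{enumerate}
\item[(i)] The space $\Omega^\infty E$ has type $(w,c)$. Indeed, $\Sigma^\infty\Omega^\infty E$ has a convergent Goodwillie tower with layers $(E^{\wedge r})_{h\Sigma_r}$.
\item[(ii)] If $Y'\to Y\to\Omega^\infty\Sigma E$ is an equivariant pointed fiber sequence and $Y$ has type $(w,c)$, then so has $Y'$. Indeed, the Eilenberg--Moore tower for $\wt C_*(Y')$ starts with $\wt C_*(Y)$. Its further layers are $C_*(Y)\otimes(\wt C_*(\Omega^\infty\Sigma E)[-1])^{\otimes s}$ for $s\ge1$.
\end{enumerate}

\subsection{Proof of Proposition \ref{p1}}\label{ss32}
Let $\cN_0$ and $\cN_1$ be the fibers of $\cG\to\GL(\Lambda)$ and of $\cG\to\cG^{\rm st}$. The group $\cG$ acts on both by conjugation.

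\begin{lemma}\label{ltype}
For $w=0,1$, the space $B\cN_w$ has type $(w,2)$.
\end{lemma}

\begin{proof}
Apply the Goodwillie tower of the identity \cite{G3} to the fibers of $K_g$, which are simply connected, and call the stages $\mathsf T_rK_g$. Mapping $K_g$ into this tower and letting $g\to\infty$ gives equivariant fiber sequences
\[
\colim_g\Map(K_g,\mathsf T_rK_g)\to\colim_g\Map(K_g,\mathsf T_{r-1}K_g)\to\Omega^\infty\Sigma E_r,
\]
pointed by the identity of $K_g$. Here
\[
E_r=\colim_g\map(\Sigma^\infty K_g,\ \partial_r\wedge K_g^{\wedge r})_{h\Sigma_r},
\]
and $\partial_r$ is a wedge of spheres of dimension $1-r$. Before taking $\Sigma_r$-orbits, the homology groups are tensor modules of weight $r-1$, and they vanish below degree $(1-r)+2r-2=r-1$. So $E_r$ has type $(r-1,r-1)$. Similarly the $0$-connected cover of $E_1$ has type $(0,1)$.

Thus $\cN_0$ and $\cN_1$ are limits of convergent towers with fibers $\Omega^\infty E_r$, $r\ge2$. The first tower starts with the identity component of $\Omega^\infty E_1$, which we translate to the zero component. The second starts with a point. By (i) and (ii), $\cN_w$ has type $(w,1)$. The bar filtration gives the lemma.
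\end{proof}

Let $\mathcal Q_0=\GL(\Lambda)$ and $\mathcal Q_1=\cG^{\rm st}$. The space $B\mathcal Q_w$ is the realization of the \v Cech nerve of $B\cG\to B\mathcal Q_w$, whose $s$-th term is $((B\cN_w)^s)_{h\cG}$. Hence, for a $\GL(\Lambda)$-module $T$, the cofiber of $C_*(B\cG;T)\to C_*(B\mathcal Q_w;T)$ is a colimit of the complexes
\begin{equation}\label{eCech}
\big(T\otimes\wt C_*((B\cN_w)^s)\big)_{h\cG}.
\end{equation}

We show by induction on $q$ that $H_q(B\cG;T)=0$ for all tensor modules $T$ of positive weight. Assume this below degree $q$. Then objects of type $(1,2)$ have no $\cG$-homology below degree $q+2$. By Lemma \ref{ltype}, this applies to \eqref{eCech} with $w=0$. So $H_q(B\cG;T)=H_q(\GL(\Lambda);T)$, which vanishes by Lemma \ref{lSc}.

Objects of type $(1,2)$ therefore have no $\cG$-homology at all. Now \eqref{eCech}, with $w=1$ and $T=\Z$, shows that $B\cG\to B\cG^{\rm st}$ is a homology equivalence. \qed

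\section{Galois symmetry of the space of self-embeddings}\label{s4}

This section proves Proposition \ref{p2}. We drop the index $r$ and let $\Phi$ be the fiber of $\cE\to\cA$. In Section \ref{ss41} we construct an automorphism of an operad. In Section \ref{ss42} we let it act on $\wh{B\cE}$, and in Section \ref{ss43} we estimate its fixed points.

\subsection{The completed little discs operad}\label{ss41}
Let $\mathsf E_V$ be the little discs operad of a Euclidean space $V$, with contractible spaces in arities $0$ and $1$. Let $\wh{\mathsf E}_V$ be its aritywise completion. Fix $q\in\Z_p^\times$ whose reduction generates $\F_p^\times$. By \cite[Theorem E]{BH1}, the operad $\wh{\mathsf E}_3$ has an automorphism $\phi_3$ of degree $q$ on $\wh{\mathsf E}_3(2)=\wh{S^2}$. We need the following equivariant form of their result in higher dimensions.

\begin{lemma}\label{lop}
The operad $\wh{\mathsf E}_d$ has an $O(m)$-equivariant automorphism $\phi$ under $\mathsf E_m$ which has degree $q$ in arity $2$.
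\end{lemma}

\begin{proof}
Let $\dim V=m$. By additivity \cite[Theorem 5.1.2.2]{Lu}, the natural map $\mathsf E_V\otimes\mathsf E_3\to\mathsf E_{V\oplus\R^3}$ is an equivalence. The completion map thus corresponds to a map from $\mathsf E_3$ to the operad of $\mathsf E_V$-algebras in $\wh{\mathsf E}_{V\oplus\R^3}$. The spaces of operations of the latter are limits of spaces of operations of $\wh{\mathsf E}_{V\oplus\R^3}$, so they are $H\F_p$-local. The map therefore extends uniquely over $\wh{\mathsf E}_3$.

Precompose the extension with $\phi_3$ and restrict to $\mathsf E_3$. This gives a map $\mathsf E_{V\oplus\R^3}\to\wh{\mathsf E}_{V\oplus\R^3}$ under $\mathsf E_V=\mathsf E_V\otimes\mathsf E_0$. It extends uniquely to an endomorphism $\phi$. All choices were contractible, so $\phi$ is natural in $V\in BO(m)$.

The interchange homotopy identifies $\mathsf E_{V\oplus\R^3}(2)$ with the join $\mathsf E_V(2)*\mathsf E_3(2)$. On the completed join $\phi$ is $\mathrm{id}*\phi_3$, which has degree $q$. The mod $p$ cohomology in every arity is generated by classes pulled back from arity $2$, so $\phi$ is an equivalence.
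\end{proof}

\subsection{The action on self-embeddings}\label{ss42}
Let $\mathsf O$ be an $O(m)$-equivariant operad under $\mathsf E_m$. Form its semidirect product with $\Omega M$, using the holonomy of $TM\oplus\R$, and let $\cD'(\mathsf O)$ be the associated symmetric monoidal category. For $\mathsf O=\mathsf E_m$ this is the category of finite disjoint unions of structured open $m$-discs.

The manifold $\mathrm{int}M\times\R$ represents an associative algebra in presheaves on $\cD'(\mathsf E_m)$, for Day convolution. Left Kan extension gives an algebra in presheaves on $\cD'(\mathsf O)$. Let $\cD(\mathsf O)$ be the category of its free modules on representable presheaves. For $\mathsf O=\mathsf E_m,\mathsf E_d,\wh{\mathsf E}_d$ and the commutative operad, we obtain
\begin{equation}
\cD_m\xrightarrow{\ i\ }\cD_d\xrightarrow{\ \rho\ }\wh\cD\longrightarrow\cF,\qquad j=\rho i.
\end{equation}
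The objects of $\cD_m$ and $\cD_d$ are disjoint unions of an open collar on $\partial_0$ and finitely many discs. The morphisms are structured embeddings relative to $\partial_0$. This is the usual description of boundary conditions by modules; see \cite{KK1}. The category $\cF$ consists of the retractive spaces $M\sqcup T$ with $T$ finite. By Lemma \ref{lop}, $\phi$ acts on $\wh\cD$ under $\cD_m$ and over $\cF$.

Let $R_Y$ and $R_U$ be the presheaves represented by $Y$ on $\cD_m$ and by $U$ on $\cD_d$. Let $h$ be the presheaf represented by the retractive space $U\simeq Y$ on $\cF$, and use the same letter for its pull-backs.

Consider the open subsets $O\subset Y$ which are objects of $\cD_m$. Those containing a given finite set of interior points form a cofiltered poset. By \cite[Theorem A.3.1]{Lu}, the presheaves $R_Y$, $R_U$ and $h$ are the colimits of the presheaves represented by the images of these $O$ in $\cD_m$, $\cD_d$ and $\cF$. Hence $R_U=i_!R_Y$, and $h$ is the left Kan extension of $R_Y$ to $\cF$.

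Embedding calculus converges when the relative handle dimension is at most $d-3$ \cite{GW}, \cite{GK}. In the language of \cite{BW}, this says $\Emb(U,U)\simeq\Map(R_U,R_U)$. Therefore
\begin{equation}\label{ePhi}
\Phi\simeq\Map_{/h}(R_Y,i^*R_U).
\end{equation}

We say that a space with a self-map $\phi$ has \emph{weight one} if $\phi-q$ is nilpotent on each of its reduced mod $p$ homology groups.

\begin{lemma}\label{lKan}
The map $i^*R_U\to j^*j_!R_Y$ is a mod $p$ homology equivalence on all fibers over $h$. At an object with two discs, the fibers of $j^*j_!R_Y\to h$ have weight one.
\end{lemma}

\begin{proof}
Let $Z_\alpha\to B_\alpha$ be a diagram of maps of spaces. A fiber of $\colim Z_\alpha\to\colim B_\alpha$ is a colimit, over a weakly contractible category, of fibers of the maps $Z_\alpha\to B_\alpha$.

Apply this twice. First write the free modules as colimits of representables on $\cD'(\mathsf E_m)$. Then write $R_Y$ as a colimit of representables on $\cD_m$. At an object with $k$ discs, the map on fibers is thereby built from the maps
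\[
\prod_a\mathsf E_d(k_a)\longrightarrow\prod_a\wh{\mathsf E}_d(k_a),\qquad\sum_ak_a=k,
\]
by weakly contractible colimits, compatibly with $\phi$. These maps are mod $p$ equivalences. For $k=2$ their targets are points or completed spheres on which $\phi$ has degree $q$. Both assertions follow from the homology spectral sequence of a colimit.
\end{proof}

Let $\Psi\to h$ be the fiberwise localization of $\rho_!R_U=j_!R_Y\to h$. Let $\wh\cE$ be the monoid of pairs consisting of an element of $\cA$ and an endomorphism of $\Psi$ covering its action on $h$. By functoriality we have homomorphisms $\cE\to\wh\cE\to\cA$. Since $\phi j=j$, the automorphism $\phi$ fixes $\Psi$ and so acts on $\wh\cE$ over $\cA$.

By adjunction the fiber of $\wh\cE\to\cA$ is
\begin{equation}\label{ePhi2}
\Phi'=\Map_{/h}(R_Y,j^*\Psi).
\end{equation}
Here $\phi$ acts through its action on the target $j^*\Psi$, which is over $h$ and under $R_Y$. By Lemma \ref{lKan}, this target is the fiberwise completion of $i^*R_U$.

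\subsection{Connectivity of the fixed points}\label{ss43}
We use the description of layers in manifold calculus \cite[\S\S8--10]{We}, \cite{GW}. Let $R_Y\to\Theta\to h$ be maps of presheaves on $\cD_m$ factoring the canonical map. For a finite set $T$ of interior points of $Y$, let $\Theta_T$ be the fiber of $\Theta\to h$ at the union of a collar and small discs around $T$.

Then $\Map_{/h}(R_Y,\Theta)$ is the limit of a tower. Its $k$-th layer is a space of sections over the unordered configuration space of $k$ points, standard near the fat diagonal and near $\partial_0$. The fiber over $T$ is the total fiber of the cube $(\Theta_{T'})_{T'\subset T}$. Since $Y$ has only $3$-handles relative to $\partial_0$,
\begin{equation}\label{elayer}
\text{total fibers $c_k$-connected}\ \Longrightarrow\ \text{$k$-th layer $(c_k-3k)$-connected}.
\end{equation}
In our cases $\Theta_T$ is contractible for $|T|\le1$, so only $k\ge2$ occurs.

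For $\Theta=i^*R_U$, the space $\Theta_T$ is the fiber of the inclusion of the configuration space into $U^T$. Fix $s\in T$. For $T'\subset T\setminus s$, let $W_{T'}$ be the fiber of $\Theta_{T'\cup s}\to\Theta_{T'}$. It is the fiber of $U\setminus T'\to U$. Since $U$ is connected with nonempty boundary,
\begin{equation}\label{eW}
W_{T'}\simeq\bigvee_{T'}S^{d-1}\wedge\Omega U_+,
\end{equation}
and the maps between these spaces are the projections. The total fiber $\Xi_T$ of $(\Theta_{T'})$ is also that of $(W_{T'})$. By the Hilton--Milnor theorem it is $(k-1)(d-2)$-connected.

As $d\ge9$, \eqref{elayer} shows that all layers for $\Phi$ are simply connected, with connectivity tending to infinity. Completion commutes with these total fibers and section spaces. So $\Phi\to\Phi'$ is the $p$-completion. Every fiber of $\wh\cE\to\cA$ is a translate of $\Phi'$ by an element of $\cE$. Hence $\wh\cE$ is grouplike and
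\begin{equation}\label{eBE}
B\wh\cE\simeq\wh{B\cE}.
\end{equation}

\begin{lemma}\label{lweight}
The map $\phi-1$ is an automorphism of $\pi_i\wh\Xi_T$ for $i\le(p-1)(d-2)$.
\end{lemma}

\begin{proof}
The cube \eqref{eW} is split. So $\pi_i\wh\Xi_T$ is the kernel of the equivariant map from $\pi_i\wh W_{T\setminus s}$ to the product of the $\pi_i\wh W_{T'}$ over proper subsets $T'$. It suffices to prove the assertion for each $\wh W=\wh W_{T'}$.

The space $\wh W_{\{t\}}=\wh\Theta_{\{s,t\}}$ has weight one by Lemma \ref{lKan}. By \eqref{eW}, the projections to these spaces detect the reduced mod $p$ homology of $\wh W$. So $\wh W$ has weight one.

Consider the Goodwillie tower of the identity at $\wh W$. Its $r$-th layer is the infinite loop space of the $r(d-2)$-connected spectrum $(\partial_r\wedge\wh W^{\wedge r})_{h\Sigma_r}$. On each mod $p$ homology group of this spectrum, $\phi-q^r$ is nilpotent. For $1\le r\le p-2$ we have $q^r\not\equiv1$ mod $p$, so $\phi-1$ is an equivalence of the completed spectrum. By the five lemma, $\phi-1$ is invertible on all homotopy groups of the completion of $\mathsf T_{p-2}\wh W$. These groups agree with those of $\wh W$ through degree $(p-1)(d-2)$.
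\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Let a superscript $\phi$ denote the homotopy equalizer of $\phi$ and the identity. By Lemma \ref{lweight} and the connectivity of $\Xi_T$, the space $\wh\Xi_T^\phi$ is $c_k$-connected, where
\[
c_k=\max(p-1,k-1)(d-2)-1.
\]
Equalizers commute with limits. So \eqref{elayer} applies to $\Phi'^\phi$, with $\Theta$ the fiberwise equalizer in $j^*\Psi$. The minimum of $c_k-3k$ is attained at $k=p$ and equals
\[
(p-1)(d-2)-1-3p=N.
\]
Thus $\Phi'^\phi$ is $N$-connected.

Let $B'$ be the fiberwise equalizer in $B\wh\cE\to B\cA$. Its fiber $(B\Phi')^\phi$ is connected, because $B\Phi'$ is simply connected. Its loop space is $\Phi'^\phi$. So the fiber is $(N+1)$-connected, and \eqref{eBE} finishes the proof.
\end{proof}

All three propositions, and hence Theorem \ref{tA}, are now established.

\section{Obstructions to realization}\label{s5}

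Theorem \ref{tB} is proved in Section \ref{ss51}, using a Gauss map and Steenrod operations. Theorem \ref{tD} is proved in Section \ref{ss52}, using Miller's theorem and the cyclotomic trace.

\subsection{Proof of Theorem \ref{tB}}\label{ss51}

\begin{lemma}\label{lGauss}
There are pointed maps $x:S^3\to C(X)$ and $\gamma:C(X)\to\Omega^{d-3}S^d$ such that $\gamma x$ has degree one.
\end{lemma}

\begin{proof}
Let $P\cong D^{d-5}$ be the cocore of the $5$-handle. The handle is trivial, so $X$ embeds in $X\setminus P=S^1\times D^{d-1}$, extending the identity up to isotopy. Hence $C(X\setminus P)\to C(X)$ is split injective on homotopy groups. By Theorem \ref{tG}(a) and (c), the composite
\[
C(X)\longrightarrow\CE(P,X)\longrightarrow\Omega^{d-5}\CE(*,X)
\]
is onto on $\pi_3$. It remains to find a map $\CE(*,X)\to\Omega^2S^d$ which is onto on $\pi_{d-2}$.

Lift an arc $e\in\CE(*,X)$ to an arc $\wt e$ in $\R\times D^{d-1}\times I$, starting at a fixed point. Let $v=(1,0,0)$ generate the deck translations. The vector $\wt e(t)+v-\wt e(s)$ is never zero. On $\partial I^2$ its last coordinate vanishes only at $(0,0)$ and $(1,1)$, where the vector equals $v$. Its direction therefore defines a map $(I^2,\partial I^2)\to(S^d,S^d\setminus\{-v\})$. This gives $\CE(*,X)\to\Omega^2S^d$.

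Now push a finger from the lower half of the standard arc once around $S^1$, and swing its tip over a small meridian sphere $S^{d-1}$ of the upper half. This is a family of arcs parametrized by $S^{d-2}$. Its degree is the linking number of the meridian sphere with the translated arc, which is $\pm1$.
\end{proof}

Let $i$ be the least integer with $2i>d$. Let $B$ be the standard finite model of the $2i(p-1)$-skeleton of $(B\Sigma_p)_{(p)}$. It has $p$-torsion homology, and one cell in each of the dimensions $2b(p-1)-1$ and $2b(p-1)$ for $1\le b\le i$. The Kahn--Priddy stable map $B\to S^0$ restricts to $\alpha_1$ on the bottom cell \cite{KP}.

Since $\Omega\sH(X)$ is an infinite loop space, the stabilization of $x$ extends over $QS^3$. We obtain
\[
f:\Sigma^3B\longrightarrow QS^3\longrightarrow\Omega\sH(X).
\]
Its adjoint is defined on $\Sigma^4B$, which has dimension at most $(p-1)(d+2)+4$.

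Suppose that this adjoint is realized $p$-adically. As $B$ has $p$-torsion homology, $f$ then lifts to $y:\Sigma^3B\to C(X)$. On the bottom cell $S^{2p}$, the map $f$ is the stabilization of $x\alpha_1$, with $\alpha_1\in\pi_{2p}S^3$. By \cite{I1}, stabilization of concordances is $k$-connected for $d\ge\max(2k+7,3k+4)$. Since $d\ge6p+7$, the restriction of $y$ to $S^{2p}$ is $x\alpha_1$. So the adjoint $\Sigma^dB\to S^d$ of $\gamma y$ is $\alpha_1$ on the bottom cell.

The reduced mod $p$ cohomology of its mapping cone has a basis $z_0,z_b,\beta z_b$ for $1\le b\le i$, with $|z_b|=d+2b(p-1)$. The cohomology of $B\Z/p$ gives
\[
\cP^1z_b=-(b+1)z_{b+1},\qquad\cP^1\beta z_b=-b\,\beta z_{b+1}\qquad(1\le b<i).
\]
Write $\cP^bz_0=c_bz_b$. Then $c_1\ne0$, since $\cP^1$ detects $\alpha_1$. Apply to $z_0$ the Adem relations
\[
\cP^1\cP^b=(b+1)\cP^{b+1},\qquad\cP^1\beta\cP^b=b\,\beta\cP^{b+1}+\cP^{b+1}\beta.
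\]
They give $(b+1)(c_{b+1}+c_b)=0$ and $b(c_{b+1}+c_b)=0$. So $c_{b+1}=-c_b$, and $\cP^iz_0\ne0$. This is impossible, because $|z_0|=d<2i$. \qed

\subsection{Proof of Theorem \ref{tD}}\label{ss52}
The second assertion follows from the first and \eqref{eBL}. Rational cohomology classes of $BG$ are detected on circle subgroups, so we may take $G=S^1$. After stabilizing we may assume $d\ge8$. Write $D=D^{d-1}\times D^1$, and let $f:BS^1\to H(D)$ be a pointed map. In this subsection $p$ is a regular odd prime, for instance $3$. Let $\Gamma=\Z/p^\infty\subset S^1$.

Fix $n\ge1$. For $T\subset\{1,\dots,n\}$ let $K_T$ be the $2$-skeleton of the simplex spanned by $T$. Embed the largest of these in the interior of $D^{d-1}$. For $T\ne\emptyset$ choose nested regular neighborhoods $X_T'$ of $K_T$, and put $X_T=X_T'\times\frac12D^1\subset D$.

\begin{lemma}\label{lcomp}
The restriction of $f$ to $B\Gamma$ lifts to $\lim_{T\ne\emptyset}H(X_T)$.
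\end{lemma}

\begin{proof}
Call a space $Z$ \emph{null} if $Z\to\Map(B\Gamma,Z)$ is an equivalence. Finite-dimensional complexes are null, by Miller's theorem \cite{Mi}. Null spaces are closed under limits and under passing to components. A fibration with null base and null fibers has null total space.

The manifold $X_T$ is simply connected, and $H_*(D,X_T)$ is free and concentrated in degree $3$. So $D$ is obtained from $X_T$ by attaching $3$-handles. Let $P$ be the union of their cocores. By Theorem \ref{tG}(a), the fiber of $H(X_T)\to H(D)$ is $\CE(P,D)$.

Embedding calculus converges in codimension $3$ \cite{GW}, \cite{GK}. It expresses both $\Emb_\partial(P,D)$ and $\Emb_\partial(P\times I,D\times I)$ as limits of spaces of framed configurations, which are finite-dimensional. So $\CE(P,D)$ is null.

The map $H(X_T)\to H(D)$ is an $H$-map of connected $H$-spaces. A small disc in $X_T$ gives it a section up to homotopy, so it is a trivial fibration. The space of pointed lifts of $f|_{B\Gamma}$ to $H(X_T)$ is therefore $\Map_*(B\Gamma,\CE(P,D))$, which is contractible. The limit over $T$ of these spaces of lifts is contractible too.
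\end{proof}

We now regard $\Wh(X)$ as a spectrum, and as a natural summand of $A(X)$. Let $LX$ be the free loop space. The cyclotomic trace \cite{BHM} gives a natural map
\begin{equation}\label{etrc}
t:\Wh(X)\to TC(X)^\wedge_p\to(\Sigma\Sigma^\infty_+LX_{hS^1})^\wedge_p\simeq\lim_{r=p^j}(\Sigma^\infty_+LX_{hC_r})^\wedge_p.
\end{equation}
For $X=*$ it is injective on rational homotopy groups. Indeed, these lie in degrees $4k+1\ge5$. At a regular odd prime the fiber of the completed trace $A(*)\to TC(*)$ is the completion of $j\vee\Sigma^{-2}ko$, where $j$ is the connective image-of-$J$ spectrum \cite{Ro}. Its rational homotopy lies in even degrees. The second map in \eqref{etrc} is a rational isomorphism above degree $1$.

Evaluating loops at the $r$-th roots of unity gives natural maps
\[
t_r:\Wh(X)\longrightarrow\Delta_r(X):=(\Sigma^\infty_+(X^r)_{hC_r})^\wedge_p.
\]
For contractible $X$ these are the components of $t$.

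Fix $r$ and take $n=3r+1$. Each cell of $K_T^r$ involves at most $3r$ vertices, and $K_T^r\cap K_{T'}^r=K_{T\cap T'}^r$. So the $n$-cube of spectra $\Delta_r(K_T)$ is cocartesian, hence cartesian. Therefore
\[
\lim_{T\ne\emptyset}\Delta_r(X_T)\simeq\Delta_r(\emptyset)=0.
\]
By Lemma \ref{lcomp} and the naturality of $\tau$, the map $t_r\tau f$ is null on $B\Gamma$. As $B\Gamma\to BS^1$ is a mod $p$ homology equivalence and the target is $p$-complete, it is null on $BS^1$.

This holds for every $r=p^j$. On a finite skeleton $\mathbb CP^k$, the groups of homotopy classes into the terms of the limit in \eqref{etrc} are compact. So there is no $\lim^1$ term, and $t\tau f$ is null on $\mathbb CP^k$. Since $t$ is rationally split injective, $\tau f$ is rationally null on every $\mathbb CP^k$. Theorem \ref{tW}(c) now gives the assertion. \qed

\begin{rem}\label{rP}
Let $L$ be the tautological line bundle on $\mathbb CP^\infty$. Petrie's equivariant map $(z,w)\mapsto(\bar zw,\,z^3+w^2)$ has degree one. It gives a fiber homotopy equivalence $S(L^2\oplus L^3)\to S(L\oplus L^6)$, and hence a map $\mathbb CP^\infty\to G/O$. Hatcher's construction turns it into a map $\mathbb CP^\infty\to\sH(*)$. By Igusa's computation \cite[\S6.4]{I2}, this map pulls $\mathbf t_k$ back to a nonzero multiple of
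\[
(2^{2k}-1)(3^{2k}-1)\,\zeta(2k+1)\,c_1(L)^{2k}.
\]
By Theorem \ref{tA}, this family is realized $p$-adically over $\mathbb CP^n$ on a disc of dimension about $2n/(p-1)$. By Theorem \ref{tD}, no nonzero multiple of it is realized over all of $\mathbb CP^\infty$ on any disc. In particular $H(D^d)\to\sH(D^d)$ never has a section.
\end{rem}

\begin{thebibliography}{PZZ2}
\bibitem[BL]{BL} J.-M. Bismut, J. Lott, Flat vector bundles, direct images and higher real analytic torsion, J. Amer. Math. Soc. 8 (1995).
\bibitem[BH1]{BH1} P. Boavida de Brito, G. Horel, On the formality of the little disks operad in positive characteristic, arXiv:1903.09191.
\bibitem[BH2]{BH2} P. Boavida de Brito, G. Horel, Galois symmetries of knot spaces, Compos. Math. 157 (2021).
\bibitem[BW]{BW} P. Boavida de Brito, M. Weiss, Manifold calculus and homotopy sheaves, Homology Homotopy Appl. 15 (2013).
\bibitem[BHM]{BHM} M. B\"okstedt, W.-C. Hsiang, I. Madsen, The cyclotomic trace and algebraic $K$-theory of spaces, Invent. Math. 111 (1993).
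\bibitem[BK]{BK} A. K. Bousfield, D. M. Kan, Homotopy limits, completions and localizations, Lecture Notes in Math. 304, 1972.
\bibitem[Dj]{Dj} A. Djament, Sur l'homologie des groupes unitaires \`a coefficients polynomiaux, J. K-Theory 10 (2012).
\bibitem[DWW]{DWW} W. Dwyer, M. Weiss, B. Williams, A parametrized index theorem for the algebraic $K$-theory Euler class, Acta Math. 190 (2003).
\bibitem[FFPS]{FFPS} V. Franjou, E. Friedlander, T. Pirashvili, L. Schwartz, Rational representations, the Steenrod algebra and functor homology, Panor. Synth\`eses 16, 2003.
\bibitem[G1]{G1} T. Goodwillie, A multiple disjunction lemma for smooth concordance embeddings, Mem. Amer. Math. Soc. 86 (1990).
\bibitem[G2]{G3} T. Goodwillie, Calculus III: Taylor series, Geom. Topol. 7 (2003).
\bibitem[GK]{GK} T. Goodwillie, J. Klein, Multiple disjunction for spaces of smooth embeddings, J. Topol. 8 (2015).
\bibitem[GKK]{GKK} T. Goodwillie, M. Krannich, A. Kupers, Stability of concordance embeddings, arXiv:2207.13216.
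\bibitem[GW]{GW} T. Goodwillie, M. Weiss, Embeddings from the point of view of immersion theory II, Geom. Topol. 3 (1999).
\bibitem[I1]{I1} K. Igusa, The stability theorem for smooth pseudoisotopies, $K$-Theory 2 (1988).
\bibitem[I2]{I2} K. Igusa, Higher Franz--Reidemeister torsion, AMS/IP Stud. Adv. Math. 31, 2002.
\bibitem[I3]{I3} K. Igusa, Axioms for higher torsion invariants of smooth bundles, J. Topol. 1 (2008).
\bibitem[KP]{KP} D. Kahn, S. Priddy, Applications of the transfer to stable homotopy theory, Bull. Amer. Math. Soc. 78 (1972).
\bibitem[Kr]{Kr} M. Krannich, A homological approach to pseudoisotopy theory I, Invent. Math. 227 (2022).
\bibitem[KK1]{KK1} M. Krannich, A. Kupers, The Disc-structure space, arXiv:2205.01755.
\bibitem[KK2]{KK2} M. Krannich, A. Kupers, Pontryagin--Weiss classes and a rational decomposition of spheres, preprint.
\bibitem[KRW]{KRW} M. Krannich, O. Randal-Williams, Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$, arXiv:2109.03500.
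\bibitem[Ku]{Ku} A. Kupers, Some finiteness results for groups of automorphisms of manifolds, Geom. Topol. 23 (2019).
\bibitem[LM]{LM} J. Lobo Fernandes, S. Mu\~noz-Ech\'aniz, Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range, arXiv:2602.08140.
\bibitem[Lu]{Lu} J. Lurie, Higher algebra, 2017.
\bibitem[Mi]{Mi} H. Miller, The Sullivan conjecture on maps from classifying spaces, Ann. of Math. 120 (1984).
\bibitem[PZZ1]{PZZ1} M. Puchol, Y. Zhang, J. Zhu, Adiabatic limit, Witten deformation and analytic torsion forms, preprint, 2020.
\bibitem[PZZ2]{PZZ2} M. Puchol, Y. Zhang, J. Zhu, A comparison between the Bismut--Lott torsion and the Igusa--Klein torsion, arXiv:2105.11985.
\bibitem[Ro]{Ro} J. Rognes, The smooth Whitehead spectrum of a point at odd regular primes, Geom. Topol. 7 (2003).
\bibitem[Sz]{Sz} M. Szymik, The rational stable homology of mapping class groups of universal nil-manifolds, arXiv:1605.06508.
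\bibitem[Wa]{Wa} F. Waldhausen, Algebraic $K$-theory of spaces, Lecture Notes in Math. 1126, 1985.
\bibitem[WJR]{WJR} F. Waldhausen, B. Jahren, J. Rognes, Spaces of PL manifolds and categories of simple maps, Ann. of Math. Stud. 186, 2013.
\bibitem[We]{We} M. Weiss, Embeddings from the point of view of immersion theory I, Geom. Topol. 3 (1999).
\bibitem[Ya]{Ya} J. Yan, A new proof of gluing formula for analytic torsion forms, arXiv:2301.02591.
\bibitem[Zh]{Zh} J. Zhu, Gluing formula of real analytic torsion forms and adiabatic limit, arXiv:1405.5698.
\end{thebibliography}
\end{document}
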